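\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\fre}{{\mathfrak{e}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calD}{{\mathcal{D}}}
\newcommand{\calH}{{\mathcal{H}}}
\newcommand{\calP}{{\mathcal{P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Extremal Polynomials in Several Variables]{Asymptotics of Chebyshev and Orthogonal Polynomials in Several Variables}
\author{Claude}
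\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Widom factors of every compact convex subset of $\bbC^d$ are at most $2$, and that Szeg\H{o}--Widom asymptotics hold if the set has an interior point. For every regular compact subset of $\bbR^d$, we find the asymptotically sharp Bernstein inequality at interior points and prove the M\'at\'e--Nevai--Totik theorem and bulk universality under a local Szeg\H{o} condition.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $\fre\subset\bbC^d$ be compact, let $\norm{\cdot}_\fre$ be the supremum norm on $\fre$, and let $\calP_n$ be the polynomials on $\bbC^d$ of total degree at most $n$. The Green's function of $\fre$ is
\begin{equation}\label{1.1}
 G(z)=\sup\{n^{-1}\log|P(z)| \mid n\ge1,\ P\in\calP_n,\ \norm{P}_\fre\le1\}
\end{equation}
It is thus the best exponent in the Bernstein--Walsh inequality
\begin{equation}\label{1.2}
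 |P(z)|\le\norm{P}_\fre\,e^{nG(z)},\qquad P\in\calP_n
\end{equation}
By a theorem of Siciak and Zaharjuta, $G$ is also the supremum of all plurisubharmonic $u$ on $\bbC^d$ with $u\le0$ on $\fre$ and $u(z)\le\log|z|+O(1)$ at infinity. The set is \emph{regular} if $G$ is finite and continuous. Then $G$ is itself such a $u$, and the \emph{equilibrium measure} $\rho_\fre=(2\pi)^{-d}(dd^cG)^d$, where $dd^c=2i\partial\bar\partial$, is a probability measure on $\fre$. See \cite[Chapter 5]{Kli} for these facts.

We ask how nearly \eqref{1.2} is attained by polynomials of a given degree, first away from $\fre$ and then, for real sets, within distance $O(1/n)$ of $\fre$.

For $P\in\calP_n$, let $P^\sharp(\lambda,z)=\lambda^nP(z/\lambda)$, a homogeneous polynomial on $\bbC\times\bbC^d$. Fix a point of one of the two types
\begin{equation}\label{1.3}
 a=(0,v),\ v\ne0,\qquad\text{or}\qquad a=(1,z_0),\ z_0\notin\fre
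\end{equation}
and put
\begin{equation}\label{1.4}
 t_n(a)=\inf\{\norm{P}_\fre \mid P\in\calP_n,\ P^\sharp(a)=1\}
\end{equation}
For the first type, the constraint says that $P$ is monic in the direction $v$. For the second, it says that $P(z_0)=1$. We call any minimizer, $T_n$, a \emph{Chebyshev polynomial}; it need not be unique when $d\ge2$. Since $t_{n+k}\le t_nt_k$, we can define
\begin{equation}\label{1.5}
 C(a)=\lim_{n\to\infty}t_n(a)^{1/n}=\inf_n t_n(a)^{1/n}
\end{equation}
Then $C(1,z_0)=e^{-G(z_0)}$, and for $d=1$, $C(0,1)$ is the logarithmic capacity. The ratios $t_n(a)/C(a)^n$ are the \emph{Widom factors}.

For $d=1$, there is a detailed theory. Faber \cite{Fab} showed that if $\fre$ is bounded by an analytic Jordan curve and $B_\fre$ is the normalized conformal map of its exterior onto $\bbD$, then
\begin{equation}\label{1.6}
 t_n/C^n\to1,\qquad T_n(z)B_\fre(z)^n/C^n\to1
\end{equation}
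K\"ovari--Pommerenke \cite{KP} have the bound $t_n\le2C^n$ for convex sets. Widom \cite{Wid} treated finite unions of smooth curves, where the limits in \eqref{1.6} give way to almost periodic functions of $n$. Christiansen--Simon--Zinchenko \cite{CSZ} did the same for finite gap subsets of $\bbR$. The starting point of this paper is the theorem of Christiansen--Simon--Yuditskii--Zinchenko \cite{CSYZ}, which covers regular Parreau--Widom subsets of $\bbR$ with the direct Cauchy theorem. In their terminology, an upper bound on the Widom factors is a \emph{Totik--Widom bound} and formulas like \eqref{1.6} are \emph{Szeg\H{o}--Widom asymptotics}. Recent work deals with corners \cite{MRW}, analytic arcs \cite{BERW} and irregular points \cite{DZ}.

These results rest on zeros, alternation and conformal maps, none of which is at hand when $d\ge2$. There one knows $n$th root asymptotics, and exact values in cases that reduce to one variable, such as a real convex body at a real point \cite{RS}. Alpan--Bayraktar--Levenberg \cite{ABL} began a study of Widom factors in $\bbC^d$, defined through an ordering of the monomials, and obtained lower bounds, notably on product sets. We know of no earlier Totik--Widom bound or analog of \eqref{1.6} for general convex sets.

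To state one, we need a replacement for $B_\fre^{-1}$. Call $\varphi\in H^\infty(\bbD,\bbC^d)$ an \emph{admissible disk} if the boundary values of $f(\zeta)=\varphi(\zeta)/\zeta$ lie in $\fre$ almost everywhere. Call it \emph{extremal} for $a$ if $C(a)a=(b,\varphi(b))$ for some $b\in\bbD$. The first of our two main results is

\begin{theorem}\label{T1.1}
Let $\fre\subset\bbC^d$ be compact and convex, and let $a$ be as in \eqref{1.3}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $n\ge1$,
\begin{equation}\label{1.7}
 C(a)^n\le t_n(a)\le2C(a)^n
\end{equation}
\item If $\fre$ has an interior point, then
\begin{equation}\label{1.8}
 \lim_{n\to\infty}t_n(a)/C(a)^n=1
\end{equation}
In that case extremal disks exist, and for any one of them and any choice of Chebyshev polynomials,
\begin{equation}\label{1.9}
 \zeta^nT_n(f(\zeta))/C(a)^n\to1
\end{equation}
uniformly on compact subsets of $\bbD$.
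\end{enumerate}
\end{theorem}

\begin{remarks}
1. No smoothness or strict convexity is assumed.

2. Both bounds in \eqref{1.7} are attained in every dimension with $v=(1,0,\dots,0)$: the lower by the unit ball of $\bbC^d$ and the upper by $[-1,1]^d$. The second example shows that (b) can fail without an interior point.

3. The description of $G$ by extremal disks is due to Lempert; see \cite{Lem85,Momm}. What is new is the construction of polynomials from them.
\end{remarks}

Now let $\fre\subset\bbR^d$, no longer assumed convex, and let $\fre^\circ$ be its interior in $\bbR^d$. The infinitesimal form of \eqref{1.4} is to find the \emph{Bernstein factor}
\begin{equation}\label{1.10}
 \beta_n(x,y)=\sup\{|\partial_yP(x)| \mid P\in\calP_n,\ \norm{P}_\fre\le1\}
\end{equation}
where $x\in\fre^\circ$, $y\in\bbR^d$ and $\partial_y=y\cdot\nabla$.

\begin{theorem}\label{T1.2}
Let $\fre\subset\bbR^d$ be compact and regular, and let $x\in\fre^\circ$.
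\begin{enumerate}[label=\textup{(\alph*)}]
\item The limit $\delta_x(y)=\lim_{t\downarrow0}G(x+ity)/t$ exists, is a norm in $y$, and is continuous in $x$. We denote the dual unit ball by
\[
 \Sigma_x=\{\xi\in\bbR^d \mid \xi\cdot y\le\delta_x(y)\text{ for all }y\in\bbR^d\}
\]
\item On $\fre^\circ$, the measure $\rho_\fre$ is absolutely continuous with density $\rho_\fre'(x)=d!\,(2\pi)^{-d}|\Sigma_x|$.
\item One has $\beta_n(x,y)\le n\delta_x(y)$ and
\begin{equation}\label{1.11}
 \lim_{n\to\infty}\beta_n(x,y)/n=\delta_x(y)
\end{equation}
Moreover, $\Sigma_x$ is the closed convex hull of the vectors
\begin{equation}\label{1.12}
 \frac{\nabla P(x)}{n\sqrt{1-P(x)^2}},\qquad n\ge1,\ P\in\calP_n\text{ real},\ \norm{P}_\fre<1
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remarks}
1. The upper bound on $\beta_n$, with a Dini derivative in place of $\delta_x$, is due to Baran \cite{Bar92,Bar95}. Its sharpness was known for $d=1$ (Totik \cite{Tot01}) and for centrally symmetric convex bodies \cite{Sar,Bar92}.

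2. Parts (a) and (b) were known for convex bodies, from Bedford--Taylor \cite{BT86} in the symmetric case and Burns--Levenberg--Ma'u--R\'ev\'esz \cite{BLMR} in general. Whether $\delta_x$ is the true Bernstein constant of a nonsymmetric convex body is a question raised in \cite{Rev,BLMR}, and \eqref{1.11} answers it. Parts (b) and (c) give the formula for $\rho_\fre'$ in terms of \eqref{1.12} that was conjectured by Baran \cite{Bar95}.
\end{remarks}

The polynomials that prove \eqref{1.11} also determine the local behavior of orthogonal polynomials. Let $d\mu=w\,dx+d\mu_s$ be a finite measure on $\fre$, with $w$ a finite Borel function vanishing off $\fre$ and $\mu_s$ singular. We call $\mu$ \emph{regular} (or Bernstein--Markov) if, uniformly in $P\in\calP_n$,
\begin{equation}\label{1.13}
 \norm{P}_\fre\le e^{o(n)}\norm{P}_{L^2(\mu)}
\end{equation}
Let $K_n(z,z')=\sum_j\pi_j(z)\overline{\pi_j(z')}$, where $\{\pi_j\}$ is an orthonormal basis of $\calP_n$ in $L^2(\mu)$. Our second main result is

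\begin{theorem}\label{T1.3}
Let $\mu$ be a regular measure on a regular compact set $\fre\subset\bbR^d$. Suppose that $\log w$ is locally integrable on an open set $U\subset\fre^\circ$. Then for almost every $x\in U$,
\begin{equation}\label{1.14}
 \lim_{n\to\infty}\frac1{n^d}K_n\Bigl(x+\frac un,x+\frac vn\Bigr)
 =\frac1{(2\pi)^dw(x)}\int_{\Sigma_x}e^{i\xi\cdot(u-\bar v)}\,d\xi
\end{equation}
uniformly for $u,v$ in compact subsets of $\bbC^d$. In particular,
\begin{equation}\label{1.15}
 \lim_{n\to\infty}\frac{K_n(x,x)}{\dim\calP_n}=\frac{\rho_\fre'(x)}{w(x)}
\end{equation}
Both limits also hold at every $x\in\fre^\circ\setminus\operatorname{supp}\mu_s$ at which $w$ is continuous and positive.
\end{theorem}

\begin{remarks}
1. For $d=1$, \eqref{1.15} is the theorem of M\'at\'e--Nevai--Totik \cite{MNT} and Totik \cite{Tot00}. Formula \eqref{1.14} is then the sine kernel universality of Lubinsky \cite{Lub09}, in the generality reached in \cite{Fin,Sim,Tot09}.

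2. For $d\ge2$, Berman--Boucksom--Witt Nystr\"om \cite{BBW} proved that $K_n(x,x)\,d\mu/\dim\calP_n\to\rho_\fre$ weakly. As far as we know, pointwise limits were available only on special sets such as the ball, simplex and cube; see, for example, \cite{Xu,KL}. Kro\'o--Lubinsky \cite{KL} transfer such limits from one measure to another on the same set, but need a model measure for which they are already known. Our proof uses no model.

3. The limit is universal in that $\mu$ enters only through $w(x)$. Its shape does depend on the set: $\Sigma_x$ is an ellipsoid for the ball and a cross-polytope for the cube.
\end{remarks}

We do not treat Widom factors of nonconvex sets, their limit for convex sets without interior, or boundary points in Theorems \ref{T1.2} and \ref{T1.3}.

The paper has two parts, which can be read independently. In Section \ref{s2}, duality attaches to an extremal disk a function $p_z(\zeta)$ that is affine in $z$ and has positive real part when $z\in\fre$. The Taylor coefficients of $1/p_z$ serve as Faber polynomials and give \eqref{1.7} in Section \ref{s3}. In Section \ref{s4}, we remove the factor $2$ by examining the atoms of the Herglotz measure of $1/p_z$. Sections \ref{s5} and \ref{s6} prove Theorem \ref{T1.2} and produce polynomials that look like prescribed plane waves near $x$. Section \ref{s7} shows that no other frequencies occur, and Section \ref{s8} deduces Theorem \ref{T1.3}.

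Throughout, $z\cdot z'=\sum z_jz_j'$ is bilinear. From Section \ref{s5} on, $C$ denotes a constant that may change from line to line.

\section{Extremal Disks Have Positive Duals} \label{s2}

In Sections \ref{s2}--\ref{s4}, $\fre$ is convex and, unless we say otherwise, has an interior point. After a translation, it contains a ball $\{|z|\le r_0\}$. The dual map built in this section is an exterior version of the one of Lempert \cite{Lem81,Lem85}. The idea of getting such maps from the Hahn--Banach theorem is due to Royden--Wong; see \cite{RWK}.

Let $dm$ be normalized arc length on $\partial\bbD$ and let $\calA$ be the set of admissible disks. It is convex and uniformly bounded. It is compact for locally uniform convergence, since then the boundary values converge weak-$*$ and $\fre$ is a countable intersection of closed half spaces. By the maximum principle,
\begin{equation}\label{2.1}
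 |P^\sharp(\zeta,\psi(\zeta))|\le\norm{P}_\fre,\qquad P\in\calP_n,\ \psi\in\calA,\ \zeta\in\bbD
\end{equation}
Let $c$ be the supremum of those $\lambda>0$ for which $\lambda a$ lies on the graph of some $\psi\in\calA$. Small constants are admissible, so $c>0$.

\begin{lemma}\label{L2.1}
There are $\varphi\in\calA$ and $b\in[0,1)$ with $ca=(b,\varphi(b))$. The point $\varphi(b)$ is on the boundary of the convex set $\{\psi(b)\mid\psi\in\calA\}$.
\end{lemma}

\begin{proof}
If $a=(0,v)$, then $c<\infty$ because $\calA$ is bounded. Suppose $a=(1,z_0)$. As $\lambda\uparrow1$, the value $\psi(\lambda)$ differs by $o(1)$, uniformly on $\calA$, from the Poisson integral of $\bar s\psi(s)$ at $\lambda$, which lies in $\fre$. Since $z_0\notin\fre$, we get $c<1$. In both cases, compactness gives $\varphi$ and $b$.

If $\varphi(b)$ were an interior point, it would equal $(1-\eps)\psi(b)$ for some $\psi\in\calA$ and $\eps\in(0,1)$. The sum of $(1-\eps)\psi$ and any constant of norm at most $\eps r_0$ is admissible. So every point near $ca$ would lie on an admissible graph, contradicting the definition of $c$.
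\end{proof}

We fix this $\varphi$ and $b$. Note that $b=0$ if $a=(0,v)$ and $b=c$ if $a=(1,z_0)$. By \eqref{2.1},
\begin{equation}\label{2.2}
 t_n(a)\ge c^n
\end{equation}

\begin{proposition}\label{P2.2}
There is $\Gamma\in H^1(\bbD,\bbC^d)$ such that the functions
\begin{equation}\label{2.3}
 p_z(\zeta)=\Gamma(\zeta)\cdot(\varphi(\zeta)-\zeta z),\quad
 B(\tau,\zeta)=\Gamma(\tau\zeta)\cdot(\varphi(\tau\zeta)-\tau\varphi(\zeta))
\end{equation}
have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $p_z(0)=1$ for all $z\in\bbC^d$, and $\Re p_z>0$ on $\bbD$ for $z\in\fre$.
\item $\Re B(\tau,\zeta)>0$ if $\zeta\in\bbD$, $|\tau|\le1$ and $\tau\ne1$.
\item For each $\zeta\in\bbD$, $B(\tau,\zeta)=1-\tau+O(|1-\tau|^2)$ as $\tau\to1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The convex set in Lemma \ref{L2.1} has $0$ as an interior point. So there is $\ell\in\bbC^d$ with $\Re\ell\cdot\psi(b)\le\Re\ell\cdot\varphi(b)=1$ for all $\psi\in\calA$. For continuous $\psi:\partial\bbD\to\bbC^d$, let
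\[
 N(\psi)=\inf\{\lambda>0\mid\bar s\psi(s)\in\lambda\fre\text{ for all }s\in\partial\bbD\}
\]
Then $N$ is sublinear, and $\Re\ell\cdot\psi(b)\le N(\psi)$ on the disk algebra. By the Hahn--Banach and Riesz theorems, there is a $\bbC^d$-valued measure $\sigma$ with $\Re\int\psi\cdot d\sigma\le N(\psi)$ for all continuous $\psi$, and $\int\psi\cdot d\sigma=\ell\cdot\psi(b)$ on the disk algebra. The measure $(s-b)\,d\sigma$ annihilates the disk algebra. By the F.\ and M.\ Riesz theorem,
\[
 (s-b)\,d\sigma=s\gamma(s)\,dm,\qquad\gamma\in H^1,\ \gamma\not\equiv0
\]

Since $\sigma$ is absolutely continuous, bounded convergence gives $\Re\int\varphi\cdot d\sigma=1$. Applied to the Fej\'er means of $\bar s\psi$, it also gives $\Re\int\psi\cdot d\sigma\le1$ for all measurable $\psi$ with $\bar s\psi(s)\in\fre$ a.e. Given $z\in\fre$ and a Borel set $E$, take $\psi(s)=sz$ on $E$ and $\psi=\varphi$ off $E$. We get $\Re\int_E(\varphi-sz)\cdot d\sigma\ge0$, so
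\[
 \Re\Bigl[\frac{s}{s-b}\,\gamma(s)\cdot(\varphi(s)-sz)\Bigr]\ge0\quad\text{a.e.}
\]
Multiply by $|s-b|^2=(s-b)(1-bs)/s$ and put $\Gamma=(1-b\zeta)\gamma$. Then $\Re p_z\ge0$ a.e.\ on $\partial\bbD$, and so on $\bbD$ because $p_z\in H^1$. Letting $z$ run through a countable dense subset of $\{|z|\le r_0\}$ gives $\Re p_0\ge r_0|\Gamma|$ a.e. Hence $p_z(0)=\Gamma(0)\cdot\varphi(0)$ is not zero.

For $|\tau|<1$, the function $B(\tau,\cdot)$ is bounded and analytic on $\bbD$, with boundary values $p_{f(s)}(\tau s)$. So $\Re B(\tau,\zeta)\ge0$ for $\zeta\in\bbD$, and by continuity this persists for $|\tau|\le1$. Now $B(\tau,0)=(1-\tau)p_0(0)$, and $1-\tau$ takes every argument in $(-\pi/2,\pi/2)$. Thus $p_0(0)>0$. Dividing $\Gamma$ by this number gives (a).

For $\tau$ as in (b), the nonnegative harmonic function $\Re B(\tau,\cdot)$ is positive at $0$, which proves (b). Finally, $B(\cdot,\zeta)$ is analytic near $\overline\bbD$, vanishes at $1$ and has positive real part on $\bbD$. Its derivative at $1$ is therefore real. That derivative is analytic in $\zeta$, so it is constant, and at $\zeta=0$ it is $-1$. This is (c).
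\end{proof}

\section{Faber Polynomials and the Totik--Widom Bound} \label{s3}

We now build polynomials from $p_z$. Define $F_n$ by the expansion at $\zeta=0$
\begin{equation}\label{3.1}
 \frac1{p_z(\zeta)}=\sum_{k=0}^\infty\frac{\zeta^k(\Gamma(\zeta)\cdot z)^k}{p_0(\zeta)^{k+1}}=\sum_{n=0}^\infty F_n(z)\zeta^n
\end{equation}
Then $F_0=1$, $F_n\in\calP_n$, and $F_n^\sharp(0,z)=(\Gamma(0)\cdot z)^n$. In particular,
\begin{equation}\label{3.2}
 F_n^\sharp(0,\varphi(0))=1
\end{equation}
For $z\in\fre$, the function $1/p_z$ has positive real part, so there is a probability measure $\nu_z$ on $\partial\bbD$ with
\begin{equation}\label{3.3}
 \frac1{p_z(\zeta)}=\int\frac{1+\zeta\bar s}{1-\zeta\bar s}\,d\nu_z(s),\qquad
 F_n(z)=2\int\bar s^{\,n}\,d\nu_z(s)\quad(n\ge1)
\end{equation}
The second formula shows that $z\mapsto\nu_z$ is weakly continuous. For $d=1$, the $F_n$ are the classical Faber polynomials and \eqref{3.3} is the representation used in \cite{KP}.

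\begin{proof}[Proof of Theorem \ref{T1.1}\textup{(a)}]
Suppose first that $\fre$ has an interior point. We claim that $t_n(a)\le2c^n$. If $a=(0,v)$, this follows from \eqref{3.2}, since $\varphi(0)=cv$ and $\norm{F_n}_\fre\le2$.

If $a=(1,z_0)$, then $b=c$ and $p_{z_0}(b)=0$. Define $Q\in\calP_n$ by
\[
 Q(z)=b^n+\frac{1-b^2}2\sum_{j=1}^nb^{n-2j}\Bigl(1-p_z(b)\sum_{k<j}F_k(z)b^k\Bigr)
\]
Summing a geometric series gives $Q(z_0)=(b^{-n}+b^n)/2$. Let $z\in\fre$, and write $q=1/p_z(b)$ and $\Pi(s)=(1-b^2)/|1-bs|^2$. Then $\Re q=\int\Pi\,d\nu_z$, and
\[
 q-\sum_{k<j}F_k(z)b^k=2b^j\int\frac{\bar s^{\,j}\,d\nu_z(s)}{1-b\bar s},\qquad
 \sum_{j=1}^nb^{n-j}\bar s^{\,j}=\frac{\bar s^{\,n}-b^n}{1-bs}
\]
Therefore
\[
 Q(z)=b^n+\frac1q\int(\bar s^{\,n}-b^n)\Pi\,d\nu_z
 =\frac1q\Bigl(\int\bar s^{\,n}\Pi\,d\nu_z+ib^n\Im q\Bigr)
\]
By the Schwarz inequality, $|Q(z)|\le(\Re q+b^n|\Im q|)/|q|\le(1+b^{2n})^{1/2}$. So $t_n(a)\le2b^n(1+b^{2n})^{-1/2}$, which proves the claim.

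With \eqref{2.2}, the claim gives $C(a)=c$ and \eqref{1.7}. It also shows that $\varphi$ is extremal.

For a general convex $\fre$, apply this to its closed $\eps$-neighborhood $\fre_\eps$, with $\eps$ small. By \eqref{1.5}, for every $k$,
\[
 t_n(a;\fre)\le t_n(a;\fre_\eps)\le2\,t_k(a;\fre_\eps)^{n/k}
\]
Let $\eps\downarrow0$, so that $t_k(a;\fre_\eps)\downarrow t_k(a;\fre)$, and then let $k\to\infty$. The lower bound in \eqref{1.7} is part of \eqref{1.5}.
\end{proof}

\section{The Widom Factors Tend to One} \label{s4}

The norms of the $F_n$ need not tend to $1$; in the plane this already fails at a corner. There the remedy is to insert a weight $h(s)$ in \eqref{3.3}, as in \cite{MRW}. Here we let the weight depend on $z$ as well.

Let $X=\{(s,sz)\mid s\in\partial\bbD,\ z\in\fre\}$, and let $\mathfrak A$ be the algebra of uniform limits of polynomials on the compact set $X\cup\{ca\}\subset\bbC\times\bbC^d$. For $h\in\mathfrak A$, define a continuous function on $\fre$ by
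\[
 J_h(z)=2\int|h(s,sz)|\,d\nu_z(s)
\]

\begin{lemma}\label{L4.1}
For every $h\in\mathfrak A$,
\begin{equation}\label{4.1}
 |h(ca)|\,\limsup_{n\to\infty}\,t_n(a)/c^n\le\norm{J_h}_\fre
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $h$, so we may take $h(\zeta,y)=\sum h_{j\alpha}\zeta^jy^\alpha$ to be a polynomial. For $n>\deg h$, let $Q_n(z)$ be the coefficient of $\zeta^n$ in $h(\zeta,\zeta z)/p_z(\zeta)$, that is,
\[
 Q_n(z)=\sum h_{j\alpha}z^\alpha F_{n-j-|\alpha|}(z)\in\calP_n
\]
By \eqref{3.3}, $Q_n(z)=2\int\bar s^{\,n}h(s,sz)\,d\nu_z$ on $\fre$, so $\norm{Q_n}_\fre\le\norm{J_h}_\fre$. Since $|Q_n^\sharp(ca)|\,t_n(a)\le c^n\norm{Q_n}_\fre$, it is enough to prove that $Q_n^\sharp(ca)\to h(ca)$.

If $a=(0,v)$, the two are equal by \eqref{3.2}. If $a=(1,z_0)$, then $p_{z_0}(\tau b)=B(\tau,b)$. So $Q_n^\sharp(ca)=b^nQ_n(z_0)$ is the coefficient of $\tau^n$ in $h(\tau b,\tau bz_0)/B(\tau,b)$. By Proposition \ref{P2.2}, this function differs from $h(ca)/(1-\tau)$ by one that is analytic near $\overline\bbD$.
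\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.1}\textup{(b)}]
For $0<r<1$, put
\[
 H_r(\zeta,y)=\Gamma(r\zeta)\cdot(\varphi(r\zeta)-ry)
\]
Then $H_r\in\mathfrak A$, $H_r(s,sz)=p_z(rs)$ and $H_r(ca)=B(r,b)$. Thus the range of $H_r$ on $X\cup\{ca\}$ is a compact subset of the open right half plane, and $u_r=(1-r)/H_r$ is in $\mathfrak A$. By Proposition \ref{P2.2}(c) and \eqref{3.3}, as $r\uparrow1$,
\[
 u_r(ca)\to1,\qquad|u_r(s,sz)|\le2,\qquad u_r(s,sz)\to2\nu_z(\{s\})
\]

Let $h_{k,r}=(u_r(2-u_r))^k$ and $J_{k,r}=J_{h_{k,r}}$. For fixed $k\ge1$, as $r\uparrow1$, we have $h_{k,r}(ca)\to1$, and $J_{k,r}(z)$ converges boundedly to
\[
 J_k(z)=2\sum_jm_j\bigl(4m_j(1-m_j)\bigr)^k
\]
where the $m_j$ are the masses of the atoms of $\nu_z$. As $k\to\infty$, $J_k(z)$ converges boundedly to the number of atoms of mass exactly $1/2$.

That number is at most one. Indeed, two such atoms would exhaust $\nu_z$. Then $1/p_z$, and so $p_z$, would have purely imaginary boundary values a.e. This is impossible, since $p_z\in H^1$ and $p_z(0)=1$.

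Fix $\eps\in(0,1)$, and let $\mathcal F$ be the family of those $J_{k,r}$ with $|h_{k,r}(ca)-1|<\eps$. By dominated convergence, used twice, every probability measure $\kappa$ on $\fre$ has $\int J\,d\kappa<1+\eps$ for some $J\in\mathcal F$. It follows that some convex combination of members of $\mathcal F$ is less than $1+\eps$ everywhere on $\fre$. For otherwise, the Hahn--Banach theorem would separate the convex hull of $\mathcal F$ from the open convex set $\{J\in C(\fre,\bbR)\mid\max J<1+\eps\}$. The separating functional would be positive, and after normalization it would be a $\kappa$ with $\int J\,d\kappa\ge1+\eps$ on $\mathcal F$.

Let $h$ be the same convex combination of the $h_{k,r}$. Then $|h(ca)|>1-\eps$ and $\norm{J_h}_\fre<1+\eps$. Since $\eps$ is arbitrary, \eqref{4.1} and \eqref{2.2} give \eqref{1.8}.

Finally, let $\varphi$ be any extremal disk, with $ca=(b,\varphi(b))$. The left side of \eqref{1.9} is $L_n(\zeta)=T_n^\sharp(\zeta,\varphi(\zeta))/c^n$. We have $L_n(b)=1$ and, by \eqref{2.1}, $|L_n|\le t_n(a)/c^n\to1$. By the maximum principle, every locally uniform limit point of $L_n$ is the constant $1$. Montel's theorem gives \eqref{1.9}.
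\end{proof}

\section{Near the Interior, the Green's Function is a Norm} \label{s5}

For the rest of the paper, $\fre\subset\bbR^d$ is compact and regular. This section proves parts (a) and (b) of Theorem \ref{T1.2}. Regularity enters through
\[
 \omega(s)=\max\{G(z)\mid z\in\bbC^d,\ \operatorname{dist}(z,\fre)\le s\}
\]
which tends to $0$ as $s\downarrow0$.

The Green's function of $[-1,1]$ obeys $G_{[-1,1]}(\zeta)\le|\zeta|$. Applying \eqref{1.2} in one variable at a time on a small cube centered at $x$, we get
\begin{equation}\label{5.1}
 G(x+z)\le C|z|,\qquad z\in\bbC^d
\end{equation}
uniformly for $x$ in compact subsets of $\fre^\circ$.

As is usual for Christoffel functions \cite{MNT,Tot00,KL}, we localize with powers of a quadratic. Let $D=2\operatorname{diam}\fre$, and for $x\in\fre$ put $q_x(z)=1-(z-x)\cdot(z-x)/D^2$. Then
\begin{equation}\label{5.2}
 \tfrac34\le q_x(z)\le e^{-|z-x|^2/D^2}\ \ (z\in\fre),\qquad q_x(x+iy)\ge1\ \ (y\in\bbR^d)
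\end{equation}
The next lemma says that $G$ is almost invariant under small real translations, with a \emph{relative} error.

\begin{lemma}\label{L5.1}
For each compact $L\subset\fre^\circ$, there are $r,C>0$ such that for $x\in L$, $y\in\bbR^d$ and $h\in\bbC^d$ with $|h|\le r$,
\begin{equation}\label{5.3}
 G(x+iy+h)\le(1+C\omega(|h|))\,G(x+iy)+C|\Im h|
\end{equation}
\end{lemma}

\begin{proof}
Choose $r$ so that the closed $2r$-neighborhood of $L$ in $\bbR^d$ lies in $\fre^\circ$, and let $C_0$ be the constant in \eqref{5.1} for that neighborhood. With $\kappa=2D^2\omega(|h|)/r^2$, consider the plurisubharmonic function
\[
 u(z)=G(z+h)+\tfrac\kappa2\log|q_x(z)|-C_0|\Im h|
\]
Let $z\in\fre$. If $|z-x|\le r$, then $G(z+h)\le C_0|\Im h|$. If $|z-x|>r$, then $G(z+h)\le\omega(|h|)\le-\frac\kappa2\log q_x(z)$. So $u\le0$ on $\fre$. As $u\le(1+\kappa)\log|z|+O(1)$ at infinity, $u\le(1+\kappa)G$. Evaluate at $x+iy$ and use \eqref{5.2}.
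\end{proof}

\begin{proposition}\label{P5.2}
For $x\in\fre^\circ$, there is a norm $\delta_x$ on $\bbR^d$ such that, as $t\downarrow0$,
\begin{equation}\label{5.4}
 G_t(z)\equiv G(x+tz)/t\to\delta_x(\Im z)
\end{equation}
locally uniformly on $\bbC^d$. The vectors \eqref{1.12} lie in $\Sigma_x$. For every $\eps>0$ and all small $r>0$,
\begin{equation}\label{5.5}
 G(x+z)\le(1+\eps)\,\delta_x(\Im z),\qquad|z|\le r
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{5.1}, the $G_t$ are locally uniformly bounded. By \eqref{5.3},
\[
 |G_t(z)-G_t(z')|\le C|\Im(z-z')|+o(1)
\]
as $t\downarrow0$, uniformly on bounded sets. By a diagonal argument, any sequence $t_j\downarrow0$ has a subsequence along which $G_t$ converges locally uniformly, and the limit has the form $g(\Im z)$. It is continuous and plurisubharmonic, so $g$ is convex. Also $g(0)=0$, and $g$ is even because $G(\bar z)=G(z)$.

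To identify $g$, fix $y\in\bbR^d$. The function $V(\zeta)=G(x+\zeta y)$ is continuous and subharmonic, and vanishes on a real interval about $0$. Its Carleman mean
\[
 M(t)=\frac2{\pi t}\int_0^\pi V(te^{i\alpha})\sin\alpha\,d\alpha
\]
is nondecreasing for small $t$. Indeed, on the upper half disk of radius $t$, $V$ is at most the harmonic function with the same boundary values. By odd reflection, the Carleman mean of that function equals $M(t)$ at all smaller radii. So $M(0+)$ exists, and for every $s>0$,
\[
 \frac2\pi\int_0^\pi\frac{g(sy\sin\alpha)}s\,\sin\alpha\,d\alpha=M(0+)
\]
By convexity, the integrand is nondecreasing in $s$, so it does not depend on $s$. Hence $g(sy)=sg(y)$ and $g(y)=M(0+)$. Thus $g$ is a seminorm that does not depend on the subsequence. We call it $\delta_x$, and \eqref{5.4} follows.

Next we recall Baran's argument. If $P\in\calP_n$ is real and $\norm{P}_\fre<1$, then $G_{[-1,1]}\circ P\le nG$. Near $(-1,1)$, we have $G_{[-1,1]}=|\Im\arccos|$. Evaluating at $x+ity$ and letting $t\downarrow0$ gives
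\begin{equation}\label{5.6}
 |\partial_yP(x)|\le n\,\delta_x(y)\sqrt{1-P(x)^2}
\end{equation}
So the vectors \eqref{1.12} lie in $\Sigma_x$. Taking $P$ linear shows that $\delta_x$ is a norm.

It now follows from \eqref{5.4} that $G(x+iy)/\delta_x(y)\to1$ as $y\to0$. This and \eqref{5.3}, with $h=\Re z$ and $y=\Im z$, give \eqref{5.5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.2}\textup{(a)} and \textup{(b)}]
By \eqref{5.3}, $\delta_{x'}\le(1+C\omega(|x'-x|))\delta_x$ for nearby points $x,x'$ of a compact subset of $\fre^\circ$. This gives continuity and completes (a).

For (b), we use that $(dd^cu)^d$ is weakly continuous under locally uniform convergence of continuous plurisubharmonic functions \cite{BT76}. For smooth convex $g$ and $z=u+iy$,
\[
 (dd^cg(\Im z))^d=d!\,\det(D^2g(y))\,du\,dy
\]
By approximation, this holds for all convex $g$ if $\det(D^2g)\,dy$ is read as the real Monge--Amp\`ere measure. For $g=\delta_x$, that measure is a point mass of size $|\Sigma_x|$ at $0$. So \eqref{5.4} says that the measures $E\mapsto t^{-d}\rho_\fre(x+tE)$ converge weakly to $d!\,(2\pi)^{-d}|\Sigma_x|$ times Lebesgue measure on $\bbR^d$. Thus $\rho_\fre$ has this number as its derivative at every $x\in\fre^\circ$. A measure whose derivative is finite everywhere in an open set has no singular part there.
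\end{proof}

\section{The Bernstein Inequality is Sharp} \label{s6}

Fix $x\in\fre^\circ$. Multiplying $P$ by a unimodular constant and taking real parts of the coefficients, we see that real polynomials suffice in \eqref{1.10}. So \eqref{5.6} gives $\beta_n(x,y)\le n\delta_x(y)$. To prove sharpness, we show that a better constant could be iterated to give a better bound on $G$.

\begin{proposition}\label{P6.1}
$\sup_n\beta_n(x,y)/n=\delta_x(y)$.
\end{proposition}

\begin{proof}
Take $|y|=1$, call the supremum $\lambda$, write $q=q_x$, and fix $\eps>0$. Choose $r_0$ so that the real ball of radius $2r_0$ about $x$ lies in $\fre$. Then choose $r\in(0,r_0)$ and $s>0$ with
\begin{equation}\label{6.1}
 \omega(r)\le\eps r_0^2/D^2,\qquad\omega(s)\le\eps r^2/D^2
\end{equation}

We first move the inequality to nearby points. Let $R\in\calP_N$ and $h\in\bbR^d$, $|h|\le r$. The polynomial $R(z+h)q(z)^{\lceil\eps N\rceil}$ is bounded by $\norm{R}_\fre$ on $\fre$. This is clear where $|z-x|\le r_0$, and follows from \eqref{1.2}, \eqref{5.2} and \eqref{6.1} elsewhere. Its derivative at $x$ is $\partial_yR(x+h)$. Hence
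\begin{equation}\label{6.2}
 |\partial_yR(x+h)|\le\lambda\,(N+2\lceil\eps N\rceil)\norm{R}_\fre
\end{equation}

Now let $P\in\calP_n$ with $\norm{P}_\fre\le1$, and put
\[
 m=\lceil\eps n\rceil,\qquad M_k=\norm{q^m\partial_y^kP}_\fre,\qquad\Lambda=\lambda(1+3\eps)^2+3\eps/D
\]
We claim that if $n\ge2/\eps$, then
\begin{equation}\label{6.3}
 M_k\le(n\Lambda)^k\qquad\text{for }0\le k\le n\Lambda s
\end{equation}
This is clear for $k=0$. On $\fre$, we have $|\partial_yq/q|\le2/D$. So the product rule and \eqref{6.2}, with $R=q^m\partial_y^{k-1}P$ and $N=n+2m$, give
\[
 |q^m\partial_y^kP|\le n\Lambda M_{k-1}\qquad\text{on }\{z\in\fre\mid|z-x|\le r\}
\]
By \eqref{1.2} and the Cauchy estimate,
\begin{equation}\label{6.4}
 \norm{\partial_y^kP}_\fre\le k!\,s^{-k}e^{n\omega(s)}
\end{equation}
So on the rest of $\fre$, \eqref{5.2} and \eqref{6.1} give $|q^m\partial_y^kP|\le(k/s)^k\le(n\Lambda)^k$. The claim follows by induction.

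Expand $P(x+ity)$ in powers of $t$. Use \eqref{6.3} and $q(x)=1$ for $k\le n\Lambda s$, and \eqref{6.4} for larger $k$. If $0<t\le s/2$, we get
\[
 |P(x+ity)|\le e^{n\Lambda t}+2\bigl(e^{\omega(s)}(t/s)^{\Lambda s}\bigr)^n
\]
For all $t$ below a threshold that is independent of $n$ and $P$, the last term is at most $2$. Applying this to high powers of any polynomial in \eqref{1.1}, we get $G(x+ity)\le\Lambda t$ for such $t$. Thus $\delta_x(y)\le\Lambda$, and we let $\eps\downarrow0$.
\end{proof}

\begin{lemma}\label{L6.2}
For each $\xi$ in the interior of $\Sigma_x$, there are $E_n\in\calP_n$ with $\sup_n\norm{E_n}_\fre<\infty$ and $E_n(x+u/n)\to e^{i\xi\cdot u}$ locally uniformly on $\bbC^d$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of $\xi\in\bbR^d$ for which such $E_n$ exist. Products of the form $E_{\lfloor tn\rfloor}E'_{\lfloor(1-t)n\rfloor}$ show that $\Xi$ is convex.

Let $R\in\calP_m$ be real with $\norm{R}_\fre<1$, and put $\vartheta=\arccos R$ and $k=\lfloor n/m\rfloor$. Both $\cos k\vartheta$ and $\sin k\vartheta/\sin\vartheta$ are polynomials in $R$ of degree at most $k$. They are bounded on $\fre$ uniformly in $k$. Hence
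\[
 E_n=e^{-ik\vartheta(x)}\Bigl(\cos k\vartheta+i\sin\vartheta(x)\,\frac{\sin k\vartheta}{\sin\vartheta}\Bigr)
\]
shows that $\nabla\vartheta(x)/m\in\Xi$. So $\Xi$ contains the symmetric set of vectors \eqref{1.12}. By Propositions \ref{P5.2} and \ref{P6.1}, that set has support function $\delta_x$, so its closed convex hull is $\Sigma_x$. A convex set whose closure contains $\Sigma_x$ contains the interior of $\Sigma_x$.
\end{proof}

Let $\calH_x$ be the Paley--Wiener space of entire functions
\[
 \Psi(u)=\int_{\Sigma_x}e^{i\xi\cdot u}\,\widehat\Psi(\xi)\,d\xi,\qquad\widehat\Psi\in L^2(\Sigma_x)
\]
with the norm of $L^2(\bbR^d)$. We use the Paley--Wiener theorem in the following form. Let $\Psi$ be entire and square integrable on $\bbR^d$. If $|\Psi(u)|\le Ce^{C|u|}$, then its Fourier transform has compact support. If $|\Psi(u)|\le Ce^{\delta_x(\Im u)}$, then $\Psi\in\calH_x$.

\begin{proposition}\label{P6.3}
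There is a dense subspace $\calD\subset\calH_x$ with the following property. For each $\Psi\in\calD$, there are $P_n\in\calP_n$ such that $\Psi_n(u)=P_n(x+u/n)$ converges to $\Psi$ locally uniformly on $\bbC^d$, and
\begin{equation}\label{6.5}
 |\Psi_n(u)|\le C(1+|u|)^{-d}\qquad\text{whenever }x+u/n\in\fre
\end{equation}
\end{proposition}

\begin{proof}
For odd $k$, $S_k(t)=\sin(k\arcsin t)/(kt)$ is a polynomial of degree $k-1$, and $|S_k(t)|\le\min(1,1/(k|t|))$ on $[-1,1]$. Given $\eps\in(0,1)$, let $k$ be the largest odd integer with $k-1\le\eps n/d^2$. For $\xi$ and $E_n$ as in Lemma \ref{L6.2}, put
\begin{equation}\label{6.6}
 P_n(z)=E_{\lfloor(1-\eps)n\rfloor}(z)\prod_{j=1}^dS_k\Bigl(\frac{z_j-x_j}D\Bigr)^d
\end{equation}
Then $P_n\in\calP_n$, \eqref{6.5} holds, and $\Psi_n$ converges to
\begin{equation}\label{6.7}
 A(\eps u)\,e^{i(1-\eps)\xi\cdot u},\qquad A(u)=\prod_{j=1}^d\Bigl(\frac{\sin(u_j/(d^2D))}{u_j/(d^2D)}\Bigr)^d
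\end{equation}
By \eqref{1.2} and \eqref{5.4}, the limit is bounded by $Ce^{\delta_x(\Im u)}$, so it lies in $\calH_x$. Let $\calD$ be the span of all these functions.

The function $A$ is the Fourier transform of an even probability density $\alpha$ of compact support. Put $\alpha_\eps=\eps^{-d}\alpha(\cdot/\eps)$. If $\Psi\in\calH_x$ is orthogonal to $\calD$, then $\widehat\Psi*\alpha_\eps$ vanishes in the interior of $(1-\eps)\Sigma_x$ for every $\eps$. Letting $\eps\downarrow0$ gives $\Psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.2}\textup{(c)}]
The upper bound on $\beta_n$ was noted above, and the statement about \eqref{1.12} was shown in the proof of Lemma \ref{L6.2}. Consider the polynomials \eqref{6.6}. By \eqref{6.5} and \eqref{6.7}, $\norm{P_n}_\fre\to1$ and $\partial_yP_n(x)/n\to i(1-\eps)\xi\cdot y$. So $\liminf\beta_n(x,y)/n\ge(1-\eps)\,\xi\cdot y$. Taking the supremum over $\xi$ and $\eps$ proves \eqref{1.11}.
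\end{proof}

\section{Local Limits are Paley--Wiener Functions} \label{s7}

This section proves a converse to Proposition \ref{P6.3}. Let $\mu$ be a regular measure on $\fre$. Call $x\in\fre^\circ$ a \emph{Szeg\H{o} point} if $w(x)>0$ and, as $t\downarrow0$,
\begin{gather}
 \int_{|x'-x|\le t}|w(x')-w(x)|\,dx'+\mu_s(\{|x'-x|\le t\})=o(t^d)\label{7.1}\\
 \int_{-t}^t|\log w(x+\tau\theta)-\log w(x)|\,d\tau=o(t)\quad\text{for a.e.\ }\theta\in S^{d-1}\label{7.2}
\end{gather}
Fix such an $x$ and let $\mu_n(E)=n^d\mu(x+E/n)$. By \eqref{7.1}, $\mu_n\to w(x)\,du$ in total variation on bounded sets, and
\begin{equation}\label{7.3}
 \mu_n(\{|u|\le R\})\le CR^d\qquad\text{for all }n\text{ and }R>0
\end{equation}

\begin{proposition}\label{P7.1}
There are $C$ and $n_0$ such that if $n\ge n_0$, $\Psi_n\in\calP_n$ and $\int|\Psi_n|^2d\mu_n\le1$, then
\begin{equation}\label{7.4}
 |\Psi_n(u)|\le Ce^{C|u|},\qquad u\in\bbC^d
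\end{equation}
Every locally uniform limit point of such a sequence $\{\Psi_n\}$ lies in $\calH_x$.
\end{proposition}

We work on the lines through $x$. There the Szeg\H{o} condition enters through a Poisson integral, as in \cite{MNT}. The passage to entire functions of exponential type follows Lubinsky \cite{Lub08}. Two known results take us from lines back to $\bbR^d$:

\begin{enumerate}[label=(\roman*)]
\item (Brudnyi--Ganzburg \cite{BG}) If $P\in\calP_k$ and $|P|\le1$ on a measurable subset of the unit ball of $\bbR^d$ with at least half its volume, then $|P|\le C_d^k$ on that ball. By \eqref{5.1} for the ball, the same holds on the unit ball of $\bbC^d$ with a larger $C_d$.
\item (Helgason \cite[Chapter I, Section 2]{Hel}) If a continuous function of compact support on $\bbR^d$ has integral zero over every hyperplane that misses a compact convex set, then it vanishes off that set. (For $d=1$ this is trivial.)
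\end{enumerate}

\begin{proof}
\emph{Step 1: an estimate on one line.} Fix $\eps\in(0,1]$ and an $r$ for which \eqref{5.5} holds. For $\theta\in S^{d-1}$, let $W_\theta(\tau)=|\log w(x+\tau\theta)-\log w(x)|$, and define
\begin{align*}
 \eta(\theta)&=\sup_{0<t\le r}\frac1t\int_{-t}^tW_\theta(\tau)\,d\tau\\
 I_n(\theta)&=\int_\bbR|\sigma|^{d-1}|\Psi_n(\sigma\theta)|^2\,\frac{w(x+\sigma\theta/n)}{w(x)}\,d\sigma
\end{align*}
In polar coordinates, the hypothesis gives
\begin{equation}\label{7.5}
 \int_{S^{d-1}}I_n(\theta)\,d\theta\le2/w(x)
\end{equation}
Consider the continuous subharmonic function $V$ on $\bbC$ and its Poisson integral $Y$:
\[
 V(s)=\log^+\bigl(|s|^{(d-1)/2}|\Psi_n(s\theta)|\bigr),\quad
 Y(s)=\frac1\pi\int_{-nr}^{nr}\frac{|\Im s|}{|s-\sigma|^2}V(\sigma)\,d\sigma
\]
Since $\log^+(AB)\le A+|\log B|$, the value $2V(\sigma)$ is at most the integrand of $I_n(\theta)$ plus $W_\theta(\sigma/n)$. The Poisson kernel at $iR$ is at most $1/(\pi R)$, and is an average of normalized indicator functions of intervals $[-t,t]$. Hence
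\begin{equation}\label{7.6}
 Y(\pm iR)\le I_n(\theta)+\eta(\theta),\qquad R\ge1
\end{equation}

By \eqref{1.2} and \eqref{1.13},
\begin{equation}\label{7.7}
 \log|\Psi_n(u)|\le o(n)+nG(x+u/n)
\end{equation}
So by \eqref{5.5}, $V(s)\le(1+\eps)\delta_x(\theta)|\Im s|+o(n)$ on $|s|=nr$, uniformly in $\theta$ and $\Psi_n$. Therefore, in the upper and in the lower half of the disk $|s|<nr$, the bounded subharmonic function
\[
 V-(1+\eps)\delta_x(\theta)|\Im s|-Y
\]
has boundary values $0$ on the open diameter and at most $o(n)$ on the semicircle. For $|s|\le nr/2$, the semicircle has harmonic measure at most $C|\Im s|/(nr)$. So for large $n$,
\begin{equation}\label{7.8}
 V(s)\le\bigl((1+\eps)\delta_x(\theta)+\eps\bigr)|\Im s|+Y(s),\qquad|s|\le nr/2,\ s\notin\bbR
\end{equation}

\emph{Step 2: proof of \eqref{7.4}.} Take $\eps=1$. By \eqref{7.2}, we can take $r$ so small that $\eta\le1$ on three quarters of the sphere. By \eqref{7.5}, there is then a set $\Theta_n$ with at least half the measure of the sphere on which $I_n+\eta\le C$. Treating $|\sigma|\le4R$ and $|\sigma|>4R$ separately, one sees that for real $\sigma$,
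\[
 \frac1{R^2}\int_{|s|\le2R}\frac{|\Im s|}{|s-\sigma|^2}\,d^2s\le\frac{CR}{R^2+\sigma^2}
\]
Since $V\ge0$, the submean inequality on disks of radius $R$, \eqref{7.8} and \eqref{7.6} give
\[
 \max_{|s|=R}V(s)\le C(R+Y(iR))\le CR,\qquad1\le R\le nr/4,\ \theta\in\Theta_n
\]
So $|\Psi_n(s\theta)|\le Ce^{C|s|}$ for $1\le|s|\le nr/4$. The same bound holds for $|s|\le1$ by the maximum principle, and for $|s|\ge nr/4$ by \eqref{7.7} and \eqref{5.1}.

Write $\Psi_n=\sum_kH_k$ with $H_k$ homogeneous of degree $k$. By the Cauchy estimate, $|H_k(\theta)|\le C^{k+1}/k!$ for $\theta\in\Theta_n$. By homogeneity, this holds on half of the real unit ball. By (i), $|H_k(u)|\le C^{k+1}|u|^k/k!$ on $\bbC^d$, with a larger $C$. Summing over $k$ proves \eqref{7.4}.

\emph{Step 3: the spectrum of a limit.} Suppose $\Psi_n\to\Psi$ along a subsequence. The convergence of $\mu_n$ gives $w(x)\int_{\bbR^d}|\Psi|^2\le1$. By \eqref{7.4}, $\widehat\Psi$ has compact support, so $\Psi$ is bounded on $\bbR^d$.

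By \eqref{7.5} and Fatou's lemma, almost every $\theta$ satisfies \eqref{7.2} and has $\liminf I_n(\theta)<\infty$ along the subsequence. Fix such a $\theta$. For any $\eps$, take $r$ so small that $\eta(\theta)<\infty$. Then \eqref{7.6} and \eqref{7.8} give
\[
 \log|\Psi(\pm iR\theta)|\le\bigl((1+\eps)\delta_x(\theta)+\eps\bigr)R+O(1),\qquad R\to\infty
\]
By the Phragm\'en--Lindel\"of principle, $|\Psi(s\theta)|\le Ce^{\delta_x(\theta)|\Im s|}$ for $s\in\bbC$, with $C=\sup_{\bbR^d}|\Psi|$. By continuity, this holds for every $\theta$.

It follows that the image of the measure $\widehat\Psi(\xi)\,d\xi$ under $\xi\mapsto\xi\cdot\theta$ is supported in $[-\delta_x(\theta),\delta_x(\theta)]$. Convolve $\widehat\Psi$ with a smooth probability density supported in $\{|\xi|\le t\}$. The result has integral zero over each hyperplane that misses the closed $t$-neighborhood of $\Sigma_x$. By (ii), it vanishes off that neighborhood. Letting $t\downarrow0$ shows that $\Psi\in\calH_x$.
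\end{proof}

\section{Proof of the Universality Theorem} \label{s8}

It remains to combine Propositions \ref{P6.3} and \ref{P7.1}.

\begin{proof}[Proof of Theorem \ref{T1.3}]
A point of $\fre^\circ\setminus\operatorname{supp}\mu_s$ at which $w$ is continuous and positive is a Szeg\H{o} point. So is almost every point of $U$. Indeed, $w>0$ and \eqref{7.1} hold a.e.\ in $U$. For fixed $\theta$, $\log w$ is locally integrable on the part in $U$ of almost every line parallel to $\theta$. So the estimate in \eqref{7.2} holds for that $\theta$ at a.e.\ $x\in U$. By Fubini's theorem, at a.e.\ $x\in U$ it holds for a.e.\ $\theta$.

Let $x$ be a Szeg\H{o} point, fix $v\in\bbC^d$, and put
\[
 k_n(u)=n^{-d}K_n(x+u/n,x+v/n)
\]
The reproducing property says that
\begin{equation}\label{8.1}
 \Psi_n(v)=\int\overline{k_n}\,\Psi_n\,d\mu_n,\qquad\Psi_n\in\calP_n
\end{equation}
By \eqref{7.4}, $\norm{k_n}_{L^2(\mu_n)}\le Ce^{C|v|}$ for large $n$. By \eqref{7.4} again,
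\begin{equation}\label{8.2}
 |k_n(u)|\le C^2e^{C(|u|+|v|)}
\end{equation}
Let $k$ be a locally uniform limit point of $\{k_n\}$. By Proposition \ref{P7.1}, $k\in\calH_x$.

Take $\Psi\in\calD$ and $\Psi_n$ as in Proposition \ref{P6.3}. Summing over dyadic shells with \eqref{6.5} and \eqref{7.3} gives
\[
 \int_{|u|>R}|\Psi_n|^2\,d\mu_n\le CR^{-d},\qquad R\ge1
\]
So the region $|u|>R$ contributes $O(R^{-d/2})$ to \eqref{8.1}, uniformly in $n$. On $|u|\le R$, the integrand converges uniformly along the subsequence and $\mu_n\to w(x)\,du$. Hence
\[
 \Psi(v)=w(x)\int_{\bbR^d}\overline{k(u)}\,\Psi(u)\,du
\]
Since $\calD$ is dense, $w(x)k$ is the reproducing kernel of $\calH_x$ at $v$. By the Plancherel theorem,
\[
 w(x)k(u)=(2\pi)^{-d}\int_{\Sigma_x}e^{i\xi\cdot(u-\bar v)}\,d\xi
\]
Thus the limit point is unique, and \eqref{1.14} holds pointwise. By \eqref{8.2} and Montel's theorem in $(u,\bar v)$, it holds locally uniformly. Finally, \eqref{1.15} follows from the case $u=v=0$, Theorem \ref{T1.2}(b), and $\dim\calP_n\sim n^d/d!$.
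\end{proof}

\end{document}
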